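\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Ec}{\mathcal E}
\newcommand{\lm}{\lambda}
\newcommand{\gm}{\gamma}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{On the space-time correlations of the KdV equation\\ with white noise initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
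We determine the large scale behavior of the KdV equation in its white noise equilibrium. When the length of the circle tends to infinity and space and time are rescaled by the same factor, the solution converges to a Gaussian field. Its two-point function spreads ballistically, with a profile given explicitly by Airy functions. This establishes for KdV the Euler scale correlations predicted by generalized hydrodynamics. The main tool is an exact contour integral formula for the evolution of moments of the Floquet exponent at the Dirichlet eigenvalues. It remains valid at the regularity of white noise and yields a transport equation for a continuum of normal modes.
\end{abstract}

\section{Introduction}

Let $\T_L=\R/L\mathbb Z$ and consider on this circle the Korteweg--de Vries (KdV) equation
\begin{equation}\label{kdv}
 \partial_tq=-\partial_x^3q+6q\partial_xq .
\end{equation}
By \cite{KT}, for every $-1\le s\le0$ and $t_0>0$ the solution map on smooth real data extends continuously to a map $H^s(\T_L)\to C([-t_0,t_0],H^s(\T_L))$. By \emph{white noise} we mean the centered real Gaussian distribution with
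\[
 \E\,q(x)q(x')=2\delta(x-x').
\]
It lies in $H^s(\T_L)$ for $s<-1/2$, and its law is invariant under the flow \cite{QV,OQV}. (These papers treat noise of mean zero. An independent mean is added by the symmetry $q\mapsto c+q(x+6ct,t)$, and the variance is normalized by $q\mapsto c^2q(cx,c^3t)$.)

Let $q$ be the solution with white noise initial data. Its two-point function
\[
 \mathcal C_L(x,t)=\E\,q(x,t)q(0,0)
\]
is a distribution in $x$, equal to $2\delta$ at $t=0$. We ask how it spreads in a large system after a long time. For $T\ge1$ and real $\zeta\in C_c^\infty(\R)$ set
\[
 q^T(\zeta,t)=T^{-1/2}\int_\R\zeta(x/T)\,q(x,Tt)\,dx .
\]
The answer involves the integrated density of states $N$, the density of states $\rho$, and the Lyapunov exponent $\gm$ of the operator $-\partial_x^2+q$, together with a velocity $v$. For $\xi\in\R$ they are given by
\begin{equation}\label{defs}
 N(\xi)=\frac1{\pi^2(\Ai^2+\Bi^2)(-\xi)},\qquad
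 \rho=\partial_\xi N,\qquad \gm=\frac{\rho}{2N},\qquad
 v(\xi)=-4\xi-\frac2{\gm(\xi)} .
\end{equation}
We shall see that $v$ is a decreasing real analytic diffeomorphism of $\R$, and that
\[
 p(v(\xi))=\frac{8\gm(\xi)^2\rho(\xi)}{|\partial_\xi v(\xi)|}
\]
defines a positive, real analytic probability density $p$.

\begin{thm}\label{main}
Let $T\to\infty$ and $L/T\to\infty$. Then $q^T$ converges, in the sense of finite dimensional distributions and of all moments, to the centered Gaussian field $q^\infty$ with covariance
\begin{equation}\label{cov}
 \E\,q^\infty(\zeta_1,t_1)\,q^\infty(\zeta_2,t_2)
 =2\iint\zeta_1(x+ut_1)\,\zeta_2(x+ut_2)\,p(u)\,dx\,du .
\end{equation}
In particular, $T\,\mathcal C_L(Tu,T)\to2p(u)$ in the sense of distributions in $u\in\R$.
\end{thm}

For the linear equation $\partial_tq=-\partial_x^3q$ the corresponding limit is $2\delta(u)$, so the ballistic spreading is a nonlinear effect. The profile is strongly asymmetric:
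\begin{equation}\label{tails}
 p(u)\sim\frac{6\sqrt3}{\pi}|u|^{-5/2}\quad(u\to-\infty),\qquad
 \log p(u)\sim-\frac16u^{3/2}\quad(u\to+\infty).
\end{equation}
No upper bound is imposed on $L$. Hence the theorem applies to every infinite volume limit of the periodic flows. We do not prove that such limits coincide with the flow on the line constructed in \cite{KMV}, and we make no claim of pointwise convergence in $u$.

\paragraph{Related results}
The invariance of white noise is due to Quastel and Valk\'o \cite{QV} on the circle and to Killip, Murphy, and Vi\c san \cite{KMV} on the line. Mixing of the latter flow is the subject of the recent preprint \cite{Mix}. Invariance and mixing determine neither the scale on which correlations spread nor their shape.

Generalized hydrodynamics predicts that the equilibrium fluctuations of an integrable system are, on the Euler scale, superpositions of independent normal modes, each moving with its own effective velocity; see \cite{DS,Sp}. For KdV the underlying kinetic equation goes back to El \cite{El}, who obtained it from the modulation equations of \cite{FFM}. Its hydrodynamic interpretation is developed in \cite{BDE,Sp}. The prediction is a theorem for hard rods \cite{LPS,Sp82}. For the Toda lattice in thermal equilibrium, Gaussian fluctuations and the scaling of two-point functions were obtained by Aggarwal and Nicoletti \cite{AN}, building on the quasiparticle description of \cite{A1,A2}. To our knowledge, Theorem~\ref{main} is the first such result for a nonlinear dispersive PDE. The formulas for $N$ and $\gm$ are classical; see \cite{FL,Hal}.

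\paragraph{Method of proof}
Our argument resembles the computation of frequencies by Kappeler and Molnar \cite{KM,KM2}. They write the rate of change of an angle variable as a contour integral involving the Floquet exponent, which is an abelian integral. They then split off the explicit part of this exponent, and what is left makes sense for rough potentials. We work on an interval $[a,b]$ of length comparable to $T$. The analogues of the angles are the moments
\[
 \Phi=\sum_n\phi(\lm_n)\kappa_n ,
\]
where $\lm_n$ are the Dirichlet eigenvalues and $\kappa_n$ is the Floquet exponent at $\lm_n$. The pairs $(\lm_n,\kappa_n)$ are the canonical variables of Flaschka and McLaughlin \cite{FM}. The explicit part of the exponent is now its expected growth, and the remainder is estimated by probabilistic means. The idea that boundary values of eigenfunctions record the positions of quasiparticles appears, for the Toda lattice, in \cite{A1}. We shall not need localization, nor follow individual quasiparticles.

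To describe the normal modes, let $y(a,b,\lm)$ be the value at $b$ of the solution of $-y''+qy=\lm y$ with $y(a)=0$, $y'(a)=1$, and put $m=\partial_by/y$. For real $\phi\in C_c^\infty(\R)$, and for $f$ holomorphic in the upper half plane $\C_+$ with distributional boundary values, define
\begin{equation}\label{Z}
 \Zc_\phi[f]=\frac1\pi\Im\int_\R\phi^\sharp(\xi)f(\xi+i0)\,d\xi,\qquad
 \phi^\sharp=\partial_\xi(\phi\gm)-i\pi\phi\rho .
\end{equation}
For instance, $\Zc_\phi[\log y]=\sum_n(\phi\gm)(\lm_n)-\int\phi\rho\log|y|\,d\xi$. For real $g\in C_c^\infty(\R^2)$ let
\[
 Y^T(g,t)=T^{-1/2}\int_\R\Zc_{g(x/T,\cdot)}\big[m(x-T,x,\cdot)\big]\,dx,
\]
where $m$ is computed from $q(\cdot,Tt)$. The first step is to show that the mode with label $\xi$ travels with velocity $v(\xi)$.

\begin{thm}\label{transport}
Let $g\in C_c^\infty(\R^2)$ and $g_t(x,\xi)=g(x+v(\xi)t,\xi)$. For every $t_0>0$ there is a constant $C$ such that
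\[
 \E\,|Y^T(g,t)-Y^T(g_t,0)|\le CT^{-1/4},\qquad |t|\le t_0,\quad T\ge1,\quad L\ge CT .
\]
\end{thm}

The second step identifies the law of the modes and recovers $q$ from them. Fix an even smooth function $0\le\vartheta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\vartheta_R=\vartheta(\cdot/R)$.

\begin{thm}\label{static}
Let $T\to\infty$ and $L/T\to\infty$.
\begin{enumerate}
\item[(i)] $Y^T(g,0)$ converges in law to a centered Gaussian of variance $\iint g^2\gm^2\rho\,dx\,d\xi$.
\item[(ii)] For all $\zeta$ and $t$,
$\displaystyle\lim_{R\to\infty}\limsup_{T\to\infty}\E\,|q^T(\zeta,t)+4Y^T(\zeta\otimes\vartheta_R,t)|^2=0$.
\end{enumerate}
\end{thm}

Theorem~\ref{main} is deduced from these two results in Section~\ref{s:main}.

\section{Preliminaries}\label{s:prelim}

We write $\lm=\xi+i\eta$. A prime denotes a derivative in space and a dot a derivative in the spectral parameter. The norm of $L^r$ of the probability space is $\|\cdot\|_r$, with $r<\infty$. The notation $A\preceq B$ means that for some $k$ one has $A\le C\eta^{-k}B$ on every bounded subset of $\C_+$, with $C$ depending on the subset.

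Let $q=Q'$ with $Q\in L^2_{\rm loc}$ real. The equation $-\psi''+q\psi=\lm\psi$ is understood as the system
\begin{equation}\label{sys}
 \psi'=Q\psi+z,\qquad z'=-(Q^2+\lm)\psi-Qz .
\end{equation}
Its solutions $(\psi,z)$ are entire in $\lm$ and depend continuously on $Q\in L^2_{\rm loc}$, locally uniformly in all other variables. If $Q$ is continuous, they are $C^1$ in $x$. Moreover,
\begin{equation}\label{wr}
 (\Im\bar\psi\psi')'=(\Im\bar\psi z)'=-\eta|\psi|^2 .
\end{equation}

For functions of $(a,b)$, the prime stands for $\partial_b$, and we put $\ell=b-a$. The zeros $\lm_1<\lm_2<\dots$ of $y(a,b,\cdot)$ are real and simple. We use the branch of $\log y$ on $\C_+$ which is real on $(-\infty,\lm_1)$. Set
\[
 \kappa_n=\log|y'(\lm_n)|,\qquad w_n=\frac{y'(\lm_n)}{\dot y(\lm_n)}=-\partial_b\lm_n .
\]
Here $y'=z$, since $y$ vanishes. For the periodic extension of $q|_{[a,b]}$, the Floquet multipliers at $\lm_n$ are $(-1)^ne^{\pm\kappa_n}$. Thus $\kappa_n$ is the value at $\lm_n$ of the abelian integral of \cite{KM,KM2}. By \eqref{wr}, $-m$ maps $\C_+$ to $\C_+$. The residues of $m$ are the $w_n$, so the Herglotz representation gives
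\begin{equation}\label{weights}
 w_n>0,\qquad \sum_n\frac{w_n}{1+\lm_n^2}\le|m(a,b,i)| .
\end{equation}
Finally, for $\lm\in\C_+$,
\begin{equation}\label{ric}
 m'=q-\lm-m^2,\qquad \dot m'=-1-2m\dot m .
\end{equation}

All our probabilistic estimates concern a single time and an interval of length $O(T)$. On such an interval the solution on $\T_L$ is a white noise, provided $L\ge CT$, and we extend it by independent noise to the line. In these estimates $Q$ is therefore a two-sided Brownian motion with quadratic variation $2\,dx$. We use the filtration generated by the noise to the left of $x$. Given a bounded set of spectral parameters, let
\[
 \Lambda(x)=\exp\big(C(1+\osc_{[x-1,x]}Q)\big),
\]
with $C$ sufficiently large. The supremum of $\Lambda$ over a unit interval has moments of all orders.

\begin{lem}\label{weyl}
Let $\lm\in\C_+$ and $\ell\ge1$.
\begin{enumerate}
\item[(i)] $|m|\le\Lambda(b)/\eta$ and $|\Im m|\ge\eta/\Lambda(b)$. If $\ell=1$, then $\|\dot y/y\|_r\preceq1$.
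\item[(ii)] The limit $m_\infty(b,\lm)=\lim_{a\to-\infty}m(a,b,\lm)$ exists. It is holomorphic in $\lm$, stationary and adapted in $b$, and solves \eqref{ric}. Moreover,
\[
 \|m-m_\infty\|_r+\|\dot m-\dot m_\infty\|_r\preceq e^{-c\eta\ell}.
\]
\item[(iii)] If $P$ is a polynomial and $h$ has compact support in $[a+1,\infty)$, then
\[
 \Big\|\int h(b)\big(P(\lm,m,\dot m)-\E P(\lm,m_\infty,\dot m_\infty)\big)\,db\Big\|_2\preceq\|h\|_{L^2}.
\]
\end{enumerate}
The constant $c>0$ depends only on $r$ and on a bound for $|\lm|$. All estimates hold uniformly for the potentials $\varepsilon q$, $0\le\varepsilon\le1$.
\end{lem}

\begin{proof}
We first show that on $I=[x-1,x]$ every solution satisfies
\begin{equation}\label{local}
 \sup_I(|\psi|^2+|\psi'|^2)\le\Lambda(x)\min\Big\{\inf_I(|\psi|^2+|\psi'|^2),\ \int_I|\psi|^2\Big\}.
\end{equation}
Normalize $Q(x)=0$ and let $o=1+\osc_IQ$. The first bound follows from Gronwall's inequality for $(\psi,z/o)$ in \eqref{sys}. For the second, let $J\subset I$ have length $\delta$. An increment of $\psi'$ equals the increment of $Q\psi$ minus the integral of $Q\psi'+\lm\psi$. Hence
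\[
 \osc_J\psi'\le Co\big(\delta^{-1/2}\|\psi\|_{L^2(J)}+\delta\sup_J|\psi'|\big).
\]
The mean of $\psi'$ with respect to a tent function on $J$ is $O(\delta^{-3/2}\|\psi\|_{L^2(J)})$. Taking $\delta$ to be a small multiple of $1/o$, we get $\sup_J(|\psi|+|\psi'|)\le Co^{3/2}\|\psi\|_{L^2(I)}$. Together with the first bound this proves \eqref{local}.

(i) By \eqref{wr} and \eqref{local}, $1+|m|^2\le\Lambda(b)|\Im m|/\eta$, which gives the bounds on $m$. If $\ell=1$, then \eqref{local} gives $|y|^{-2}\le\Lambda(b)(1+|m|^2)$, and Cauchy's estimate gives $|\dot y|\le C\Lambda(b)$.

(ii) Let $\psi$ be the solution with $\psi(b)=0$, $\psi'(b)=1$, and let $K(\ell)=\int_{b-\ell}^b|\psi|^2$. By Weyl's theory \cite[Chapter 9]{CL}, which uses only \eqref{wr} and the constancy of Wronskians, the numbers $m(a_1,b,\lm)$, $a_1\le a$, lie in a disc of radius $(2\eta K(\ell))^{-1}$. From \eqref{wr} and \eqref{local} we get $K(1)\ge1/\Lambda(b)$ and
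\[
 \eta K(n)=|\Im\bar\psi\psi'|(b-n)\le\Lambda(b-n)\big(K(n+1)-K(n)\big).
\]
The variables $\Lambda(b-n)$, $n\ge0$, are independent and identically distributed, and $\E(1+\eta/\Lambda)^{-r}\le1-c\eta$. Thus $\|1/K(\ell)\|_r\le Ce^{-c\eta\ell}$. This gives the estimate for $m$. The other claims follow from Vitali's theorem and Cauchy's estimate.

(iii) By (i) and (ii), replacing $m$ by $m_\infty$ costs $\preceq\int|h|e^{-c\eta\ell}\,db\preceq\|h\|_{L^2}$. Since $m(x-d,x,\cdot)$ is independent of $m_\infty(x-d,\cdot)$, the covariance of $P(\lm,m_\infty,\dot m_\infty)$ at two points at distance $d$ is $\preceq e^{-c\eta d}$. Young's inequality completes the proof.
\end{proof}

\section{The averaged Floquet exponent $F$}

Let $\omega=e^{-i\pi/3}$. For $\lm\in\overline{\C_+}$ and $\tau\ge0$ define
\[
 F(\lm)=-\partial_\lm\log\Ai(\omega\lm),\qquad
 e_\lm(\tau)=\frac{\Ai(\omega(\lm+i\tau))}{\Ai(\omega\lm)} .
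\]
By Lemma~\ref{airy}, $F$ is holomorphic near $\overline{\C_+}$ and equals $\gm-i\pi N$ on $\R$. The function $e_\lm$ is the only bounded solution of
\begin{equation}\label{ode}
 \partial_\tau^2e_\lm=(\lm+i\tau)e_\lm,\qquad e_\lm(0)=1 .
\end{equation}
Together with its derivatives it decays faster than exponentially, locally uniformly in $\lm$, and $\partial_\tau e_\lm(0)=-iF$. Put
\[
 F_0=F,\qquad F_1=4\lm F+2 .
\]

\begin{lem}\label{means}
\begin{enumerate}
\item[(i)] For $\lm\in\C_+$ one has
\[
 \E e^{-i\tau m_\infty}=e_\lm(\tau),\qquad \E m_\infty=F_0,\qquad \E(6\lm m_\infty+2m_\infty^3)=F_1 .
\]
\item[(ii)] On $\R$, for $j=0,1$,
\[
 \Im F_j=-\pi(4\xi)^jN,\qquad \Re F_j=(-v)^j\gm,\qquad \Im\dot F_j=-\pi(-v)^j\rho .
\]
\item[(iii)] $\Zc_\phi[F]=0$ and $\Zc_\phi[\dot F]=2\int\phi\gm^2\rho\,d\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We follow Halperin \cite{Hal}. The function $f(\tau)=\E e^{-i\tau m_\infty}$ is smooth and bounded on $[0,\infty)$, since $\Im m_\infty<0$ and all moments are finite. By \eqref{ric}, It\^o's formula, and stationarity,
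\[
 -\tau^2f+i\tau(\lm f-\partial_\tau^2f)=0 .
\]
Hence $f=e_\lm$. Differentiating at $\tau=0$ gives $\E m_\infty=F$ and $\E m_\infty^3=1-\lm F$.

(ii) For $j=1$ we have $\Re F_1=4\xi\gm+2=-v\gm$, and $\partial_\xi(4\xi N)=(4\xi+2/\gm)\rho=-v\rho$ because $\rho=2\gm N$. The other identities are immediate.

(iii) Integrating by parts, $\Zc_\phi[F]=-\int(\partial_\xi(\phi\gm)N+\phi\rho\gm)=0$. In the same way, $\Zc_\phi[\dot F]=\int\phi(\gm\dot\rho-\rho\dot\gm)$. Finally, $\gm\dot\rho-\rho\dot\gm=\gm^2\partial_\xi(\rho/\gm)=2\gm^2\rho$.
\end{proof}

The deviation of $\log y$ from $\ell F$ is close to a martingale, as in Gordin's method \cite{Go}. Here the martingale is explicit. For $\Im z\le0$ let
\[
 S_\lm(z)=i\int_0^\infty e^{-i\tau z}e_\lm(\tau)\,d\tau,\qquad
 \Sigma_\lm(z)=\int_0^zS_\lm,\qquad
 G(x,\lm)=S_\lm(m_\infty(x,\lm)).
\]
For $\lm$ in a bounded subset of $\overline{\C_+}$ we have $|S_\lm(z)|\le C$ and $|\Sigma_\lm(z)|\le C|z|$. For $\xi\in\R$ let $\mathsf n(b,\xi)$ be the number of zeros of $y(a,\cdot,\xi)$ in $(a,b]$.

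\begin{lem}\label{mart}
\begin{enumerate}
\item[(i)] For $\lm\in\C_+$ one has $(m_\infty-F)\,dx=G\,dQ-d\Sigma_\lm(m_\infty)$.
\item[(ii)] $G=\E^*(m_\infty+m_\infty^*)^{-1}$, where $\E^*$ averages over an independent copy $m_\infty^*$. Moreover, $\Im G>0$ and $\E G=-\dot F$.
\item[(iii)] For $\xi\in\R$ let $\Mc(b)=\int_a^bS_\xi(m(a,x,\xi))\,dQ(x)$, where $S_\xi(\infty)=0$. Then
\[
 \log|y'-iy|-\ell\gm=\Re\Mc+O(1),\qquad
 \mathsf n-\ell N=-\tfrac1\pi\Im\Mc+O(1).
\]
The errors are bounded by a deterministic constant, locally uniformly in $\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Transforming \eqref{ode} gives
\begin{equation}\label{poisson}
 \partial_zS_\lm-(\lm+z^2)S_\lm=F-z .
\end{equation}
Now apply It\^o's formula to $\Sigma_\lm(m_\infty)$.

(ii) The first two claims follow from Lemma~\ref{means}(i). That lemma also gives $\E G=i\int_0^\infty e_\lm^2\,d\tau$. By \eqref{ode}, a primitive of $-ie_\lm^2$ is $(\partial_\tau e_\lm)^2-(\lm+i\tau)e_\lm^2$. Therefore $\E G=-F^2-\lm=-\dot F$.

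(iii) For real $z$,
\[
 S_\xi(z)-\frac1{z-i}=i\int_0^\infty e^{-i\tau z}\big(e_\xi(\tau)-e^{-\tau}\big)\,d\tau .
\]
Repeated integration by parts shows that this function has an asymptotic expansion in powers $z^{-k}$, $k\ge2$. The expansion is the same at $\pm\infty$ and may be differentiated. By Fourier inversion the integral of the function over $\R$ vanishes. Its primitive $\beta$ with $\beta(\pm\infty)=0$ is therefore smooth on the circle $\R\cup\{\infty\}$, and bounded locally uniformly in $\xi$.

Thus $H=\log(y'-iy)+\beta(y'/y)$ is a smooth function of $(y,y')$ on the universal cover of $\R^2\setminus\{0\}$. Where $y\ne0$, it equals $\log|y|+\Sigma_\xi(m)$ up to a locally constant function. The pair $(y,y')$ solves $dy=y'\,db$, $dy'=y\,dQ-\xi y\,db$. By \eqref{poisson}, It\^o's formula reads
\[
 dH=F\,db+S_\xi(m)\,dQ
\]
where $y\ne0$, and hence everywhere by continuity of its coefficients. So $\log(y'-iy)=\ell F+\Mc-\beta(m)$. Take real and imaginary parts, and use that $\mathsf n$ is the integer part of $-\arg(y'-iy)/\pi$.
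\end{proof}

\section{Moments of the Dirichlet data}

Fix a real $\phi\in C_c^\infty(\R)$ and set
\[
 \Phi=\sum_n\phi(\lm_n)\kappa_n,\qquad U_\phi=\Zc_\phi[\log y].
\]
We write contour integrals around the real axis as
\[
 [h,f]=-\frac1\pi\Im\int_\R h(\xi)f(\xi+i0)\,d\xi,\qquad h\in C_c^\infty(\R,\C),
\]
so that $\Zc_\phi[f]=-[\phi^\sharp,f]$; see Appendix~\ref{a:bv}. If $h$ is real and $f$ is a real meromorphic function with simple poles at the $\lm_n$, then $[h,f]=\sum_nh(\lm_n)\operatorname{Res}_{\lm_n}f$.

For a functional $H(a,b;q)$ let $\check H(a,b;q)=H(-b,-a;q(-\,\cdot))$. Then $\check y=y$ and $\check\kappa_n=-\kappa_n$. Define
\[
 \alpha_0=m,\quad B_0=1,\qquad
 \alpha_1=-m''+6\lm m+2m^3,\quad B_1=4\lm+2q(b).
\]
We split off the explicit part of the Floquet exponent by writing
\[
 \log y=\ell F+X,\qquad \kappa_n=\ell\gm(\lm_n)+\tilde\kappa_n .
\]
For $j=0,1$ introduce the remainder
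\begin{equation}\label{R}
\begin{split}
 R_j={}&\big[\phi,(\alpha_j-F_j)\dot X+B_j\dot m\big]\\
 &+\sum_n\dot\phi(\lm_n)\tilde\kappa_nB_j(\lm_n)w_n-\int\dot\phi\,(4\xi)^jN\Re X\,d\xi .
\end{split}
\end{equation}

\begin{prop}\label{identity}
For every smooth solution of \eqref{kdv}, the function $\Psi=\ell U_\phi-\Phi$ satisfies
\[
 \partial_b\Psi=2U_\phi+R_0,\qquad
 \partial_t\Psi=-2U_{v\phi}-2\ell\Zc_\phi[\check\alpha_1]+R_1+\check R_1 .
\]
\end{prop}

\begin{proof}
Let $M$ be the transfer matrix of $(\psi,\psi')$ from $a$ to $b$. Then $M_{12}=y$ and $M_{22}=y'$, while $M_{11}$ is the reflection of $y'$. By the Lax pair of KdV,
\[
 \partial_bM=V_0(b)M,\qquad \partial_tM=V_1(b)M-MV_1(a),\qquad
 V_j=\begin{pmatrix}A_j&B_j\\C_j&-A_j\end{pmatrix}.
\]
Here $A_0=0$, $A_1=-q'$, and $C_j$ is a polynomial in $\lm$. By \eqref{ric}, $A_j+B_jm=\alpha_j$.

Let $D_j$ denote the variation induced by $D_jM=V_j(b)M$. Then
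\[
 D_jy=A_jy+B_jy'=\alpha_jy,\qquad D_jy'=C_jy-A_jy' .
\]
Evaluating at $\lm_n$ we find
\[
 D_j\lm_n=-B_jw_n,\qquad
 D_j\kappa_n=-A_j+\frac{\dot y'}{y'}D_j\lm_n=-\frac{A_j\dot y+B_j\dot y'}{\dot y}.
\]
The last fraction is the residue at $\lm_n$ of $(A_j\dot y+B_j\dot y')/y=\alpha_j\dot y/y+B_j\dot m$. Hence
\begin{equation}\label{DPhi}
 D_j\Phi=-\big[\phi,\alpha_j\,\partial_\lm\log y+B_j\dot m\big]-\sum_n\dot\phi(\lm_n)\kappa_nB_j(\lm_n)w_n .
\end{equation}

Insert the splittings of $\log y$ and $\kappa_n$. The residue of $\alpha_j$ at $\lm_n$ is $B_jw_n$, and $\phi\dot F+\dot\phi\gm=\phi^\sharp$. So the terms with the factor $\ell$ add up to $\ell\Zc_\phi[\alpha_j]$. The other terms add up to $-R_j$ plus
\begin{align*}
 -[\phi F_j,\dot X]-\int\dot\phi\,(4\xi)^jN\Re X\,d\xi
 &=\big[\partial_\xi(\phi F_j)-i\dot\phi\Im F_j,X\big]\\
 &=\big[\partial_\xi(\phi\Re F_j)+i\phi\Im\dot F_j,X\big]
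 =\big[((-v)^j\phi)^\sharp,X\big],
\end{align*}
where we used Lemma~\ref{means}(ii). By Lemma~\ref{means}(iii) this equals $-U_{(-v)^j\phi}$. We have shown that
\[
 D_0\Phi=\ell\Zc_\phi[\alpha_0]-U_\phi-R_0,\qquad
 D_1\Phi=\ell\Zc_\phi[\alpha_1]+U_{v\phi}-R_1 .
\]
Since $\partial_b\Phi=D_0\Phi$ and $\partial_bU_\phi=\Zc_\phi[\alpha_0]$, the first identity follows.

The variation $-MV_1(a)$ changes $y$ by $A_1y-B_1M_{11}$ and $M_{11}$ by $-A_1M_{11}-C_1y$, with coefficients evaluated at $a$. As $q'$ changes sign under reflection, this variation is the reflection of $-D_1$. Using $\check\Phi=-\Phi$ and $\check y=y$ we conclude that
\[
 \partial_t\Phi=\ell\Zc_\phi[\alpha_1+\check\alpha_1]+2U_{v\phi}-R_1-\check R_1,\qquad
 \partial_tU_\phi=\Zc_\phi[\alpha_1-\check\alpha_1].
\]
This gives the second identity.
\end{proof}

To pass to rough potentials we average over the endpoints. Let $\zeta$ be supported in a fixed compact interval. Choose $\chi\in C_c^\infty(\R)$ with $\int\chi=1$, supported at distance at least $1$ to the left of that interval. Set
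\[
 \av H_\zeta=T^{-2}\iint\chi(a/T)\,\zeta(b/T)\,H(a,b)\,da\,db .
\]
On the domain of integration, $T\le\ell\le CT$.

\begin{lem}\label{rough}
The averages of $U_\phi$, $R_0$, $R_1$, $\check R_1$, and $\ell\Zc_\phi[\check\alpha_1]$ extend continuously to $Q\in L^4_{\rm loc}$. Along every solution of \eqref{kdv} in $H^{-3/4}(\T_L)$,
\begin{equation}\label{weak}
 \frac d{dt}\av{2U_\phi+R_0}_{\zeta'}
 =\frac1T\av{2U_{v\phi}+2\ell\Zc_\phi[\check\alpha_1]-R_1-\check R_1}_{\zeta''}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{ric} and $\alpha_1=A_1+B_1m$,
\begin{equation}\label{parts}
 \dot X'=\dot m-\dot F,\qquad \dot X''=-1-2m\dot m,\qquad
 B_1\dot m=-\dot m''+2m+6(\lm+m^2)\dot m .
\end{equation}
Integrate by parts twice in $b$ in the terms containing $m''$ or $\dot m''$, and twice in $a$ in their reflections. The integrands in all brackets then become polynomials in $m$, $\dot m$, $X$, $\dot X$, or in their reflections, of degree at most three in $m$. The functions $m-Q(b)=z/y$, $\dot m$, $X$, and $\dot X$ are jointly continuous in $(a,b,\lm,Q)$. By \eqref{wr}, $|y|\ge c\eta$ locally uniformly, so they are bounded by powers of $1/\eta$. By Lemma~\ref{bv}, the averaged brackets are continuous on $L^4_{\rm loc}$. This includes the integral in \eqref{R}, which is a bracket with $X$.

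The sums in \eqref{R} are locally finite, and $\lm_n$, $\kappa_n$, $w_n$ are continuous. The only term which needs further attention is $2q(b)\Ec(b)$, where
\[
 \Ec=\sum_n\dot\phi(\lm_n)\tilde\kappa_nw_n .
\]
By \eqref{sys}, $\Ec'$ is a polynomial of degree at most two in $Q(b)$ with jointly continuous coefficients. Hence
\begin{equation}\label{qE}
 \int\zeta(b/T)\,q\,\Ec\,db=-\int Q\,\big(\zeta(b/T)\Ec\big)'\,db
\end{equation}
is continuous on $L^4_{\rm loc}$.

For smooth solutions, \eqref{weak} is the identity $\partial_t\partial_b\Psi=\partial_b\partial_t\Psi$. Its time integrated form extends to $H^{-3/4}(\T_L)$ by \cite{KT} and the embedding $H^{1/4}\subset L^4$.
\end{proof}

\section{Estimate of the remainders}

For white noise the averages of $U_\phi$ in \eqref{weak} are of order $T^{1/2}$. We show that the other terms are smaller. From now on, when $\phi$ and $\zeta$ are supported in fixed compact sets, the constants are bounded by $C\|\phi\|_{C^k}\|\zeta\|_{C^k}$ for some fixed $k$.

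\begin{prop}\label{rem}
For white noise and $T\ge1$,
\[
 \|\av{R_0}_\zeta\|_1+\|\av{R_1}_\zeta\|_1+\|\av{\check R_1}_\zeta\|_1\le CT^{1/4},\qquad
 \|\av{\ell\Zc_\phi[\check\alpha_1]}_{\zeta''}\|_1\le C .
\]
\end{prop}

\begin{proof}
Fix $a$ and write $\zeta_T=\zeta(b/T)$. We show that
\[
 \Big\|\int\zeta_TR_j\,db\Big\|_1\le CT^{5/4}.
\]
This gives the bounds for $R_0$ and $R_1$. The bound for $\check R_1$ follows by reflection, with the roles of $\chi$ and $\zeta$ exchanged.

\emph{Step 1: the bracket in \eqref{R}.} By Lemma~\ref{weyl}(i),(iii) and $\E\dot m_\infty=\dot F$,
\[
 \|\dot X(b)\|_2\preceq T^{1/2},\qquad \|\dot X(b)-\dot X(b_1)\|_2\preceq|b-b_1|^{1/2}.
\]
Let $P_0=m$ and $P_1=6\lm m+2m^3$. Cover the support of $\zeta_T$ by $O(T^{1/2})$ disjoint intervals $J$ of length at most $T^{1/2}$, and pick $b_J\in J$. By Lemma~\ref{weyl}, Lemma~\ref{means}(i), and the Cauchy--Schwarz inequality,
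\begin{align*}
 \Big\|\dot X(b_J)\int_J\zeta_T(P_j-F_j)\,db\Big\|_1&\preceq T^{3/4},\\
 \int_J\big\|(P_j-F_j)(\dot X(b)-\dot X(b_J))\big\|_1\,db&\preceq T^{3/4}.
\end{align*}
Summing over $J$ gives $\|\int\zeta_T(P_j-F_j)\dot X\,db\|_1\preceq T^{5/4}$. By \eqref{parts}, the remaining integrals $\int m\,(\zeta_T\dot X)''\,db$ and $\int\zeta_TB_j\dot m\,db$ have $L^1$ norm $\preceq T$. Lemma~\ref{bv} now bounds the contribution of the bracket by $CT^{5/4}$.

\emph{Step 2: the second line of \eqref{R}, without the term $2q\Ec$.} Let $k(b,\xi)=\log|y'-iy|-\ell\gm$. Then $\tilde\kappa_n=k(b,\lm_n)$ and $\Re X=k-\log|m-i|$. Each $\lm_n$ is a decreasing $C^1$ function of $b$ with derivative $-w_n$. Changing variables in each summand, we get
\begin{equation}\label{coarea}
 \int\sum_nh(b,\lm_n)w_n\,db=\iint h(b,\xi)\,\mathsf n(db,\xi)\,d\xi .
\end{equation}
The quantity to be estimated is therefore
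\[
 \int\dot\phi\,(4\xi)^j\Big\{\int\zeta_Tk\,d_b(\mathsf n-\ell N)+N\int\zeta_T\log|m-i|\,db\Big\}\,d\xi .
\]
The function $\log|m-i|$ is nonnegative and harmonic on $\C_+$. Its integral over the support of $\phi$ is thus at most $C\log|m(a,b,i)-i|$. So the second term is $O(T)$ in $L^1$.

Since $S_\xi$ is bounded, $\|\sup_{\ell\le CT}|\Mc|\,\|_r\le CT^{1/2}$. By Lemma~\ref{mart}(iii), $\|\mathsf n\|_r\le CT$, and replacing $k$ by $\Re\Mc$ in the first term costs $O(T)$ in $L^1$. Integration by parts gives
\[
 \int\zeta_T\Re\Mc\,d_b(\mathsf n-\ell N)
 =-\int(\mathsf n-\ell N)\big(\zeta_T\Re S_\xi(m)\,dQ+\zeta_T'\Re\Mc\,db\big).
\]
As $\|\mathsf n-\ell N\|_2\le CT^{1/2}$ and $|\zeta_T'|\le C/T$, this is $O(T)$ in $L^1$ as well.

\emph{Step 3: the term $2q\Ec$.} The process $\Ec$ is adapted and $C^1$. Hence \eqref{qE} equals the It\^o integral $\int\zeta_T\Ec\,dQ$. By the Cauchy--Schwarz inequality, \eqref{weights}, Lemma~\ref{weyl}(i), and \eqref{coarea},
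\[
 \int\zeta_T^2\Ec^2\,db\le C\sup_{\ell\le CT}\Lambda(b)\cdot\iint|\dot\phi|\,\zeta_T^2k^2\,\mathsf n(db,\xi)\,d\xi .
\]
The supremum has expectation $O(T^{1/2})$. By the bounds in Step 2, the double integral has expectation $O(T^2)$. The Burkholder--Davis--Gundy inequality yields $\|\int\zeta_T\Ec\,dQ\|_1\le CT^{5/4}$.

\emph{Step 4: the term containing $\check\alpha_1$.} We have $\check\alpha_1=-\partial_a^2\check m+6\lm\check m+2\check m^3$. Integrate by parts twice in $a$ in the first term, and replace $\check m$ by its limit as $b\to\infty$. By Lemma~\ref{weyl}(ii) and Lemma~\ref{bv}, the error is $O(1)$ in $L^1$. What remains is an affine function of $b$ integrated against $\zeta''(b/T)$, and this vanishes.
\end{proof}

\section{Proof of Theorem~\ref{transport}}

We first represent the modes at a fixed time by stochastic integrals.

\begin{lem}\label{repr}
Let $g$ be supported in a fixed compact set and let $L\ge CT$. With $Q$ and $G$ computed from the noise at time $Tt$, extended to the line,
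\[
 \Big\|Y^T(g,t)-T^{-1/2}\int\Zc_{g(x/T,\cdot)}[G(x,\cdot)]\,dQ(x)\Big\|_2\le C\|g\|_{C^k}T^{-1/2}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{weyl}(ii) and Lemma~\ref{bv} we may replace $m(x-T,x,\cdot)$ by $m_\infty(x,\cdot)$. By Lemma~\ref{means}(iii) we may then subtract $F$. Write $\Zc$ as an area integral by Lemma~\ref{bv}, and insert Lemma~\ref{mart}(i). As $G$ is bounded, the area integral and the stochastic integral commute. After an integration by parts, the remaining term is
\[
 T^{-3/2}\int\Zc_{(\partial_xg)(x/T,\cdot)}\big[\Sigma_\lm(m_\infty(x,\lm))\big]\,dx .
\]
It is $O(T^{-1/2})$ in $L^2$, since $\|\Sigma_\lm(m_\infty)\|_2\preceq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transport}]
Let $\mathcal Ag=v(\xi)\partial_xg$ and
\[
 E(g,t)=Y^T(g,t)-Y^T(g,0)-\int_0^tY^T(\mathcal Ag,s)\,ds .
\]
Since $\partial_bU_\phi=\Zc_\phi[m]$, we have $\av{U_\phi}_{\zeta'}=-T\av{\Zc_\phi[m]}_\zeta$. By Lemma~\ref{weyl}(ii) and Lemma~\ref{bv}, at time $Tt$ this equals $-T^{1/2}Y^T(\zeta\otimes\phi,t)$ up to an error $O(1)$ in $L^1$. Integrate \eqref{weak} over $[0,Tt]$ and divide by $-2T^{1/2}$. By the invariance of white noise, Proposition~\ref{rem} applies at every time. We obtain
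\[
 \|E(\zeta\otimes\phi,t)\|_1\le C\|\zeta\|_{C^k}\|\phi\|_{C^k}T^{-1/4},\qquad|t|\le t_0 .
\]
Expand a general $g$ in a Fourier series on a large square, and multiply by fixed cutoffs in $x$ and $\xi$. This gives $\|E(g,t)\|_1\le C\|g\|_{C^{k_1}}T^{-1/4}$ for some $k_1$ and all $g$ supported in a fixed compact set.

Along each path, $Y^T(\cdot,s)$ is a distribution which depends continuously on $s$. The definition of $E$ implies
\[
 \frac d{ds}\,(Y^T-E)(g_{t-s},s)=E(\mathcal Ag_{t-s},s).
\]
Consequently
\[
 Y^T(g,t)-Y^T(g_t,0)=E(g,t)+\int_0^tE(\mathcal Ag_{t-s},s)\,ds .
\]
The functions $g_s$, $|s|\le t_0$, form a bounded set in $C_c^\infty(\R^2)$, and the theorem follows.
\end{proof}

\section{The covariance of the normal modes}

We abbreviate $G=G(0,\cdot)$. By Lemma~\ref{repr}, the mode with test function $\phi$ is a stochastic integral with integrand $\Zc_\phi[G]$. The field $q$ itself has the integrand $1$. The next lemma relates the two, by moving the contour to infinity.

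\begin{lem}\label{complete}
As $R\to\infty$, $\Zc_{\vartheta_R}[G]\to-1/4$ in $L^2$. In particular, $8\int\gm^2\rho\,d\xi=1$.
\end{lem}

\begin{proof}
Extend $\gm$ to $\overline{\C_+}$ as $\Re F$, so that $\partial_\eta\gm=\pi\rho$ on $\R$. Let $\theta(\lm)=\vartheta(|\lm|)$, and note that $\partial_\eta\theta=0$ on $\R$. If $f$ is holomorphic near $\overline{\C_+}$, then the Cauchy--Riemann equations and Green's formula give
\[
 \Zc_{\vartheta_R}[f]
 =\frac1\pi\int_\R\vartheta_R\,(\gm\,\partial_\eta\Re f-\Re f\,\partial_\eta\gm)\,d\xi
 =\frac1\pi\int_{\C_+}\Re f\;\Delta\big(\theta(\lm/R)\gm\big)\,dA .
\]
Apply this to $G(\cdot+i\varepsilon)$ and let $\varepsilon\to0$. Put $G_R(\lm)=R^{1/2}G(R\lm)$, $\gm_R(\lm)=R^{-1/2}\gm(R\lm)$, and $K=\{\lm\in\C_+:1\le|\lm|\le2\}$. As $\gm$ is harmonic,
\begin{equation}\label{green}
 \Zc_{\vartheta_R}[G]=\frac1\pi\int_K\Re G_R\,\big(\gm_R\Delta\theta+2\nabla\gm_R\cdot\nabla\theta\big)\,dA .
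\end{equation}
By Lemma~\ref{airy}, $\gm_R\to\Re\sqrt{-\lm}$ in $C^1(\overline K)$.

By scaling, $R^{-1/2}m_\infty(0,R\lm)$ has the law of $m_\infty(0,\lm)$ for the potential $R^{-3/4}q$. For fixed $\ell$, the function $m$ is continuous in the potential. The uniformity in Lemma~\ref{weyl}(ii) thus shows that $R^{-1/2}m_\infty(0,R\lm)\to\sqrt{-\lm}$ in probability. By Lemma~\ref{mart}(ii) and the lower bound in Lemma~\ref{weyl}(i),
\[
 G_R(\lm)\to\frac1{2\sqrt{-\lm}}\quad\text{in every }L^r,\qquad\lm\in\C_+ .
\]
The kernels $(1+s\lm)/(s-\lm)$ of the Herglotz representation are bounded in $L^{3/2}(K)$, uniformly in $s\in\R\cup\{\infty\}$. Hence $\|G_R\|_{L^{3/2}(K)}\le C|G_R(i)|$. By uniform integrability, $\|G_R-1/(2\sqrt{-\lm})\|_{L^1(K)}$ tends to $0$ in $L^1$. It is bounded in $L^4$, so it tends to $0$ in $L^2$ as well.

For $\lm=re^{i\varphi}$ we have $\Re\sqrt{-\lm}=r^{1/2}\sin(\varphi/2)$ and $\Re(1/\sqrt{-\lm})=r^{-1/2}\sin(\varphi/2)$. The limit of \eqref{green} is therefore
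\[
 \frac1{2\pi}\int_0^\pi\sin^2\frac\varphi2\,d\varphi\int_0^\infty\big(r\partial_r^2\vartheta+2\partial_r\vartheta\big)\,dr=-\frac14 .
\]
Finally, Lemma~\ref{mart}(ii) and Lemma~\ref{means}(iii) give
\begin{equation}\label{EZ}
 \E\,\Zc_\phi[G]=-2\int\phi\gm^2\rho\,d\xi .
\end{equation}
The last claim follows by taking $\phi=\vartheta_R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{static}]
(i) Let $\Gamma(\phi_1,\phi_2)=2\E\,\Zc_{\phi_1}[G]\Zc_{\phi_2}[G]$. Since $G$ is bounded on bounded sets, $\Gamma$ is continuous in the $C^1$ norm on functions with a fixed compact support. By the ergodic theorem, the quadratic variation of the stochastic integral in Lemma~\ref{repr} converges in $L^1$ to
\[
 \mathcal V(g)=\int\Gamma\big(g(x,\cdot),g(x,\cdot)\big)\,dx .
\]
By the central limit theorem for continuous martingales, $Y^T(g,0)$ converges in law to a centered Gaussian of variance $\mathcal V(g)$.

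We compute $\Gamma$ from a symmetry imposed by the dynamics. Theorem~\ref{transport} and the invariance of white noise imply $\mathcal V(g_t)=\mathcal V(g)$. Polarize this identity, insert $\zeta\otimes\phi_1$ and $\zeta'\otimes\phi_2$, and differentiate at $t=0$. The result is
\[
 \Gamma(v\phi_1,\phi_2)=\Gamma(\phi_1,v\phi_2).
\]
As $v$ is a diffeomorphism, polynomials in $v$ are dense in $C^1$ of any compact interval. So $v$ may be replaced here by any smooth function. For large $R$ we get
\[
 \Gamma(\phi_1,\phi_2)=\Gamma(\phi_1,\phi_2\vartheta_R)=\Gamma(\phi_1\phi_2,\vartheta_R).
\]
By Lemma~\ref{complete} and \eqref{EZ}, the right hand side tends to $\int\phi_1\phi_2\gm^2\rho\,d\xi$. This proves (i).

(ii) By Lemma~\ref{repr} and the It\^o isometry,
\[
 \lim_{T\to\infty}\E\,|q^T(\zeta,t)+4Y^T(\zeta\otimes\vartheta_R,t)|^2
 =2\|\zeta\|_{L^2}^2\,\E\big(1+4\Zc_{\vartheta_R}[G]\big)^2 .
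\]
By Lemma~\ref{complete} this tends to $0$ as $R\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:main}

Let $W^T=\sum_{j=1}^nq^T(\zeta_j,t_j)$ and
\[
 g_R(x,\xi)=-4\vartheta_R(\xi)\sum_{j=1}^n\zeta_j(x+v(\xi)t_j).
\]
By Theorem~\ref{static}(ii) and Theorem~\ref{transport},
\[
 \lim_{R\to\infty}\limsup_{T\to\infty}\E\,|W^T-Y^T(g_R,0)|=0 .
\]
By Theorem~\ref{static}(i), $Y^T(g_R,0)$ converges in law to a centered Gaussian. As $R\to\infty$, its variance tends to
\[
 16\iint\Big(\sum_j\zeta_j(x+v(\xi)t_j)\Big)^2\gm^2\rho\,dx\,d\xi
 =2\iint\Big(\sum_j\zeta_j(x+ut_j)\Big)^2p(u)\,dx\,du .
\]
Hence $W^T$ converges in law to the centered Gaussian with this variance. By the Cram\'er--Wold theorem, the finite dimensional distributions of $q^T$ converge to those of $q^\infty$. Once $L/T$ is large, each $q^T(\zeta,t)$ is itself a centered Gaussian of variance $2\|\zeta\|_{L^2}^2$. Products of such variables are therefore uniformly integrable, and all moments converge.

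By the same variance formula, the convergence of the covariance to \eqref{cov} extends to compactly supported $\zeta_1,\zeta_2\in L^2(\R)$. With $t_1=1$ and $t_2=0$, it states that $T\mathcal C_L(T\,\cdot,T)\to2p$ when tested against the convolution of $\zeta_1$ with $\zeta_2(-\,\cdot)$. Every $h\in C_c^\infty(\R)$ is a sum of two such convolutions, namely
\[
 h=h'*\big((1-x)\mathbf 1_{[0,1]}\big)+h*\mathbf 1_{[0,1]} .
\]
This completes the proof.\qed

\appendix

\section{Boundary values of holomorphic functions}\label{a:bv}

The following is the standard estimate by almost analytic extension, as in the Helffer--Sj\"ostrand formula.

\begin{lem}\label{bv}
Let $f$ be holomorphic on $\C_+$ with $|f|\preceq1$, and let $h$ be smooth and supported in a compact interval $I$. For every sufficiently large integer $k$,
\[
 \int_\R h(\xi)f(\xi+i0)\,d\xi=\int_{I\times(0,1)}h_kf\,dA,\qquad |h_k|\le C_k\|h\|_{C^{k+1}}\eta^k,
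\]
where $h_k$ depends linearly on $h$ and not on $f$. In particular, let $f$ be a random function of this kind. If $\|f\|_r\preceq A$, then $\|[h,f]\|_r\le CA$. If $\|f\|_r\preceq e^{-c\eta T}$, then $\|[h,f]\|_r\le C_jT^{-j}$ for every $j$.
\end{lem}

\begin{proof}
Let $\tilde h(\lm)=\vartheta(2\eta)\sum_{l\le k}h^{(l)}(\xi)(i\eta)^l/l!$ and $h_k=2i\partial_{\bar\lm}\tilde h$. Apply Stokes' theorem to $\tilde h(\lm)f(\lm+i\varepsilon)\,d\lm$ and let $\varepsilon\to0$. The last two claims follow from Minkowski's inequality with $k$ large.
\end{proof}

\section{Airy functions}

\begin{lem}\label{airy}
\begin{enumerate}
\item[(i)] $F$ is holomorphic near $\overline{\C_+}$, satisfies $\dot F=F^2+\lm$, and equals $\gm-i\pi N$ on $\R$. As $R\to\infty$, $R^{-1/2}F(R\lm)\to\sqrt{-\lm}=-i\sqrt\lm$ in $C^1$ on compact subsets of $\overline{\C_+}\setminus\{0\}$.
\item[(ii)] On $\R$ one has $\gm>0$, $\rho>0$, and $\dot v<-4$. The asymptotics \eqref{tails} hold.
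\end{enumerate}
\end{lem}

\begin{proof}
We use classical formulas from \cite[Chapter 9]{DLMF}.

(i) The zeros of $\Ai$ are negative, whereas $\arg(\omega\lm)\in[-\pi/3,2\pi/3]$. The equation for $F$ is the Riccati form of Airy's equation. The values on $\R$ follow from
\[
 \Ai(\omega\xi)=\tfrac12e^{i\pi/3}(\Ai-i\Bi)(-\xi),\qquad \Ai\Bi'-\Ai'\Bi=1/\pi .
\]
The limit follows from $\Ai'(z)/\Ai(z)\sim-\sqrt z$ for $|\arg z|\le3\pi/4$ and Cauchy's estimate.

(ii) One has
\[
 \frac1{N(\xi)}=\sqrt\pi\int_0^\infty s^{-1/2}e^{-\xi s-s^3/12}\,ds .
\]
Thus $2\gm$ is the mean and $-2\dot\gm$ the variance of $s$ under the probability measure proportional to the integrand. Hence $\gm>0$, $\rho>0$, and $\dot v=-4+2\dot\gm/\gm^2<-4$.

As $\xi\to+\infty$, the integral gives $N\sim\sqrt\xi/\pi$, $\gm\sim1/(4\xi)$, and $\dot\gm\sim-1/(4\xi^2)$. So $\dot v\to-12$ and $p(v(\xi))\sim\xi^{-5/2}/(48\pi)$. As $\xi\to-\infty$, Laplace's method gives $\log N\sim-\frac43|\xi|^{3/2}$, $\gm\sim|\xi|^{1/2}$, and $\dot v\to-4$. These relations imply \eqref{tails}.
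\end{proof}

\end{document}
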